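\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tR}{\widetilde R}
\newcommand{\tN}{\widetilde N}
\newcommand{\thh}{\tilde h}
\newcommand{\td}{\tilde d}
\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde q}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Expansive homeomorphisms, plane continua and shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-degenerate plane continuum which admits an expansive homeomorphism separates the plane into at least four components. The Plykin attractor shows that this number is best possible. In particular, no non-separating plane continuum other than a point is expansive, and neither is any plane continuum with two or three complementary domains. We make no assumption on dimension or local connectivity, and the homeomorphism need not extend to the plane. Along the way we show that an expansive homeomorphism of any curve of stable shape induces a free group automorphism of exponential growth.
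\end{abstract}

\maketitle

\section{Introduction}

This paper relates two measures of the complexity of a compact subset of the plane: the dynamics it can support, and the number of pieces into which it cuts the plane.

A homeomorphism $h$ of a compact metric space is \emph{expansive} if there is an $e>0$ such that any two distinct points are moved more than $e$ apart by some $h^n$, $n\in\Z$. Hyperbolic attractors supply the basic examples. It is an old problem to decide which \emph{continua} (compact, connected metric spaces) admit such a map. Williams \cite{W} found the first example, on the dyadic solenoid, and Plykin \cite{P} constructed an expanding attractor in the plane. Plykin's attractor has four \emph{complementary domains}, that is, its complement has four components.

For simpler plane continua the known results are negative. Jakobsen and Utz \cite{JU} excluded the circle and the disc, and Kato \cite{K1} all locally connected plane continua. Mouron excluded tree-like continua \cite{M1}, hence one-dimensional plane continua with one complementary domain, and later one-dimensional plane continua with two \cite{M3}. He also showed that a two-dimensional plane continuum can be expansive \cite{M2}. This work leaves two questions which, as far as we know, have remained open. Can a non-separating plane continuum admit an expansive homeomorphism? Can a plane continuum with three complementary domains admit one? The theorem of Lewowicz and Hiraide \cite{L,H}, that the sphere has no expansive homeomorphism, does not apply, since $h$ is defined only on the continuum.

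Our aim is to answer both questions, and so to determine the least number of complementary domains of an expansive plane continuum.

The starting point is an idea of Clark and Hunton \cite{CH}. They study a one-dimensional attractor through the endomorphism of a free group given by its Williams presentation. If the attractor lies in a surface, then a $\lim^1$ obstruction vanishes, the attractor has \emph{stable shape}, and the endomorphism may be replaced by an automorphism. An arbitrary expansive homeomorphism has no Williams presentation. We show that stability by itself recovers enough of the structure of an attractor to produce a geodesic lamination, and that in dimension two it is always possible to pass to a subcontinuum where this argument applies.

Background on shape and on continua may be found in \cite{B,MS} and \cite{Ku,N} respectively.

\subsection{Our main results}

\begin{theorem}\label{thm1}
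Let $X$ be a compact subset of the plane with at most three complementary domains. If $X$ admits an expansive homeomorphism, then $X$ is totally disconnected.
\end{theorem}

Plykin's attractor shows that `three' cannot be replaced by `four'. Inserting further sources at its periodic points gives expansive continua with any larger finite number of complementary domains.

The proof divides according to dimension. By a \emph{curve} we mean a one-dimensional continuum, and we call a curve \emph{stable} if it is shape equivalent to a wedge of finitely many circles, possibly none. A homeomorphism of a stable curve induces an automorphism $\varphi$ of a free group of finite rank, well defined up to inner automorphisms. The first part of our next result does not involve the plane.

\begin{theorem}\label{thm2}
Let $h$ be an expansive homeomorphism of a curve $X$.
\begin{enumerate}
\item If $X$ is stable, then $\varphi$ or $\varphi^{-1}$ grows exponentially. In particular, $X$ does not have the shape of a point or of a circle.
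\item If $X$ lies in the sphere, then it has at least four complementary domains.
\end{enumerate}
\end{theorem}

Part (1) contains the two non-existence theorems of Mouron quoted above. It does not imply part (2), because a free group of rank two has automorphisms of exponential growth.

When $X$ has interior, its frontier is invariant and one-dimensional, but may have infinitely many complementary domains. So Theorem \ref{thm2} cannot simply be applied to the frontier. We overcome this as follows.

\begin{theorem}\label{thm3}
Let $X$ be a proper compact subset of the sphere with $k<\infty$ complementary domains, and suppose that $X$ is not totally disconnected. If $h$ is an expansive homeomorphism of $X$, then $X$ contains a curve which has at most $k$ complementary domains and is invariant under a positive power of $h$.
\end{theorem}

Powers of an expansive homeomorphism are expansive, as are its restrictions to compact invariant sets. Theorem \ref{thm1} therefore follows at once from Theorems \ref{thm2} and \ref{thm3}.

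Section 2 contains the shape theory and plane topology that we use, and Section 3 the facts about expansive homeomorphisms. In Section 4 we treat dimension one and prove Theorem \ref{thm2}. In Section 5 we treat dimension two and prove Theorem \ref{thm3}.

\section{Shape theory}

\subsection{Stability and lifting.}
We regard the plane as a subset of the round sphere $S^2$. A \emph{compactum} is a non-empty compact metric space. The only consequence of stability that we need concerns the sets $[X,G]$ of homotopy classes of maps to graphs.

\begin{definition}
A \emph{model} for a compactum $X$ is a map $p\colon X\to R$ to a wedge of finitely many circles (possibly a point) such that composition with $p$ gives a bijection $[R,G]\to[X,G]$ for every finite connected graph $G$.
\end{definition}

A shape equivalence to a polyhedron is induced by a map, so every stable curve has a model. The next lemma is essentially due to Borsuk \cite[Ch.\ VII]{B}.

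\begin{lemma}\label{plane}
Let $X$ be a proper compact subset of $S^2$.
\begin{enumerate}
\item If $X$ is a continuum with $k<\infty$ complementary domains, then it lies in a compact connected surface $N\subset S^2$ with $k$ boundary circles such that $X\hookrightarrow N$ is a shape equivalence. Composing with a homotopy equivalence from $N$ to a wedge of $k-1$ circles gives a model.
\item If $X$ does not separate $S^2$, then the map to a point is a model.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), each complementary domain is an open disc. Exhausting these by concentric discs expresses $X$ as the intersection of surfaces $N_0\supset N_1\supset\cdots$ in which every inclusion is a homotopy equivalence. Take $N=N_0$.

In (2), exhaust $S^2-X$ by compact connected surfaces. This shows that $X$ has arbitrarily small neighbourhoods which are finite disjoint unions of discs. Any map from $X$ to a connected graph extends over one of them, and so is null-homotopic.
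\end{proof}

Let $p\colon X\to R$ be a model and $d$ a metric on $X$. Give $R$ a path metric. As $R$ is a Lipschitz neighbourhood retract in the plane, $p$ is homotopic to a Lipschitz map. After rescaling $R$ we may thus assume that $p$ is $1$-Lipschitz. Let $F=\pi_1(R)$, and let $(\tR,\rho)$ be the universal covering tree. Put
$$\tX=\{(x,v)\in X\times\tR\mid v\text{ lies over }p(x)\},\qquad
\td\big((x,v),(y,w)\big)=\max\{d(x,y),\rho(v,w)\}.$$
Then $\tX$ is a proper metric space on which $F$ acts freely, properly and cocompactly by isometries, with quotient $X$. The projection $\tp\colon\tX\to\tR$ changes distances by at most $\diam X$, so $\tX$ is quasi-isometric to $\tR$ and to $F$.

Choose $\kappa>0$ so that every essential loop in $R$ has length at least $4\kappa$. Then
\begin{equation}\label{systole}
\rho(v,gv)\geqslant4\kappa\qquad\text{for all }v\in\tR\text{ and }1\neq g\in F.
\end{equation}
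Since $p$ is $1$-Lipschitz, two points of $\tX$ at distance at most $\kappa$ have images in $X$ at the same distance. Also, if $d(x,y)\leqslant\kappa$, then each lift of $x$ is at distance $d(x,y)$ from some lift of $y$.

\begin{prop}\label{lift}
Let $p\colon X\to R$ be a model.
\begin{enumerate}
\item Any map $q\colon X\to G$ to a finite connected graph lifts to a map $\tq\colon\tX\to T$ to the universal cover $T$ of $G$. There is a constant $A_0$ with $d_T(\tq x,\tq y)\leqslant A_0(\td(x,y)+1)$ for all $x,y$.
\item Any homeomorphism $h$ of $X$ lifts to a homeomorphism $\thh$ of $\tX$ with $\thh(gx)=\varphi(g)\thh(x)$ for an automorphism $\varphi$ of $F$. Both $\thh$ and $\thh^{-1}$ are uniformly continuous quasi-isometries.
\end{enumerate}
\end{prop}

\begin{proof}
We have $q\simeq fp$ for some $f\colon R\to G$. Lift $f$ to the universal covers, compose with $\tp$, and lift the homotopy. This gives $\tq$, equivariant with respect to $f_*\colon F\to\pi_1(G)$. The estimate follows from equivariance and cocompactness.

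For (2), write $ph\simeq sp$ and $ph^{-1}\simeq s'p$. Then $ss'p\simeq p\simeq s'sp$, so $s$ is a homotopy equivalence and $\varphi=s_*$ is an automorphism. By (1), $ph$ has a $\varphi$-equivariant lift $\psi\colon\tX\to\tR$. Set $\thh(x,v)=(hx,\psi(x,v))$. This covers $h$ and is bijective on each fibre, so it is a homeomorphism. The last assertion again follows from equivariance and cocompactness.
\end{proof}

\subsection{Some plane topology}
We use the following standard facts about continua; see \cite{N} and \cite[\S\S47, 48]{Ku}.
\begin{itemize}
\item The subcontinua of a compactum form a compact space in the Hausdorff metric.
\item Each point of a continuum $C$ lies in subcontinua of every diameter between $0$ and $\diam C$.
\item A continuum in $S^2$ which meets both sides of a closed round annulus has a subcontinuum that lies in the annulus and meets both boundary circles.
\item If a continuum $U$ meets two disjoint closed sets $S_1,S_2$, then $U-(S_1\cup S_2)$ has a connected subset whose closure meets both. (Take a subcontinuum irreducible between $S_1$ and $S_2$ and remove its points in $S_1\cup S_2$.)
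\end{itemize}

We also need the non-planarity of the graph $K_{3,3}$ in the following form.

\begin{lemma}\label{K33}
Let $a_1,a_2,a_3,b_1,b_2,b_3$ be points of $S^2$, and for each $i,j$ let $E_{ij}\subset S^2$ be a continuum containing $a_i$ and $b_j$. Then $E_{ij}\cap E_{kl}\neq\emptyset$ for some $i\neq k$ and $j\neq l$.
\end{lemma}

\begin{proof}
Otherwise, replace each $E_{ij}$ by a path from $a_i$ to $b_j$ in a small neighbourhood of it. This gives a map $K_{3,3}\to S^2$ under which disjoint edges have disjoint images. No such map exists, by the theorem of van Kampen, Hanani and Tutte \cite{vK,T}.
\end{proof}

\begin{lemma}\label{theta}
Let $Z\subset S^2$ be compact, and let $D$ be a small open round disc which contains no complementary domain of $Z$. Suppose that $S_1,S_2$ are disjoint continua in $Z\cap D$, and that $U_1,U_2,U_3$ are disjoint continua in $Z\cap D$, each meeting both $S_1$ and $S_2$. Then some $U_j$ meets the interior of $Z$.
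\end{lemma}

\begin{proof}
Suppose not. Choose connected sets $C_j\subset U_j-(S_1\cup S_2)$ whose closures meet both $S_1$ and $S_2$. Choose points $b_j\in C_j$, $a_1\in S_1$, $a_2\in S_2$ and $a_3\notin D$.

There is a path $E_{3j}$ from $b_j$ to $a_3$ which misses $S_1$, $S_2$ and each $U_l$ with $l\neq j$. It runs along a short arc from $b_j$ to a point outside $Z$, then in a complementary domain of $Z$ to a point outside $D$, and finally in $S^2-D$.

Take disjoint open neighbourhoods $O_j$ of the $U_j$, with $O_j$ missing $E_{3l}$ for $l\neq j$. The component of $O_j-(S_1\cup S_2)$ containing $C_j$ is path connected, and its closure meets both $S_1\cap U_j$ and $S_2\cap U_j$. Hence $O_j$ contains a path $\alpha_j$ from $b_j$ to $S_1$ which misses $S_2$, and a path $\beta_j$ from $b_j$ to $S_2$ which misses $S_1$. The continua $E_{1j}=S_1\cup\alpha_j$, $E_{2j}=S_2\cup\beta_j$ and $E_{3j}$ contradict Lemma \ref{K33}.
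\end{proof}

\section{Expansive homeomorphisms}

\subsection{An adapted metric}
Let $h$ be an expansive homeomorphism of a compactum $X$. We use the following theorem to fix the metric on $X$ for the rest of the paper.

\begin{theorem}[Fathi {\cite[Theorem 5.1]{F}}]\label{fathi}
There are a metric $d$ defining the topology of $X$, and constants $\lambda>1$ and $\varepsilon>0$, such that for all $x,y\in X$
$$\max\{d(hx,hy),\,d(h^{-1}x,h^{-1}y)\}\geqslant\min\{\lambda d(x,y),\,\varepsilon\}.$$
\end{theorem}

Fix $0<c<\varepsilon$; we are free to decrease $c$. Write $x\sim_u y$ if $d(h^nx,h^ny)\leqslant c$ for all $n\leqslant0$, and $x\sim_s y$ if this holds for all $n\geqslant0$. These are closed relations. Each statement below has a counterpart obtained by replacing $h$ with $h^{-1}$.

\begin{lemma}\label{hyp}
Let $x,y,z\in X$.
\begin{enumerate}
\item If $x\sim_u y$, then $d(h^{-n}x,h^{-n}y)\leqslant\lambda^{-n}d(x,y)$ for all $n\geqslant0$.
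\item If $x\sim_u y\sim_u z$ and $d(x,y)+d(y,z)\leqslant c$, then $x\sim_u z$.
\item If $x\sim_u y$ and $x\sim_s y$, then $x=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\sim_u y$ with $x\neq y$, and put $t_j=d(h^jx,h^jy)$. Theorem \ref{fathi} gives $\max\{t_{j-1},t_{j+1}\}\geqslant\lambda t_j$ for $j<0$. If $t_{j-1}\geqslant\lambda t_j$ for some such $j$, then the inequality at $j-1$ forces $t_{j-2}\geqslant\lambda t_{j-1}$, and so on. This contradicts the bound $t_i\leqslant c$. Hence $t_{j+1}\geqslant\lambda t_j$ for all $j<0$, which is (1). Part (2) follows from (1), and so does (3) on applying (1) to $h^nx$ and $h^ny$ for large $n$.
\end{proof}

\subsection{Stable and unstable continua}
To avoid a clash with the shape-theoretic meaning of `stable', we use the following terms.

\begin{definition}
A \emph{$u$-continuum} is a subcontinuum of $X$ any two of whose points are related by $\sim_u$. An \emph{$s$-continuum} is defined in the same way using $\sim_s$.
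\end{definition}

Both classes are closed under taking subcontinua and Hausdorff limits. By Lemma \ref{hyp}(3), a $u$-continuum and an $s$-continuum have at most one point in common. The next lemma is a form of the arguments of Ma\~n\'e \cite{Ma} and Kato \cite{K2}. A set $Z$ is \emph{invariant} if $h(Z)=Z$.

\begin{lemma}\label{cont}
Let $Z\subset X$ be closed and invariant.
\begin{enumerate}
\item If $Z$ contains no non-degenerate $s$-continuum, then every sufficiently small subcontinuum of $Z$ is a $u$-continuum. Thus, unless $Z$ is totally disconnected, it contains a non-degenerate continuum of one of the two kinds.
\item If $C$ is a non-degenerate $u$-continuum, then $h^n(C)$ contains a $u$-continuum of diameter $c$ for all large $n$.
\item If $Z$ contains a non-degenerate $u$-continuum, then it has a closed invariant subset $B$, not totally disconnected, each point of which lies on a $u$-continuum of diameter $c$ in $Z$.
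\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $C_i\subset Z$ are continua with $\diam C_i\to0$, none of them a $u$-continuum. Let $n_i\geqslant0$ be least such that $\diam h^{-n_i}C_i>c$. Then $n_i\to\infty$. A Hausdorff limit $S$ of a subsequence of the $h^{-n_i}C_i$ has $\diam S\geqslant c$ and $\diam h^jS\leqslant c$ for all $j\geqslant1$. So $h(S)$ is a non-degenerate $s$-continuum in $Z$.

(2) Any subcontinuum of $h(C)$ of diameter at most $c$ is a $u$-continuum. If $\diam h(C)\leqslant c$, then $\diam h(C)\geqslant\lambda\diam C$ by Lemma \ref{hyp}(1). Hence each point of $h(C)$ lies on a $u$-continuum in $h(C)$ of diameter at least $\min\{c,\lambda\diam C\}$. Now iterate.

(3) Let $B_0$ be the union of the $u$-continua of diameter $c$ in $Z$. It is closed. By (2) and its proof, $B_0$ is non-empty, $h(B_0)\subset B_0$, and every $h^n(B_0)$ contains a continuum of diameter $c$. Take $B=\bigcap_{n\geqslant0}h^n(B_0)$.
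\end{proof}

\section{Continua of dimension one}

Throughout this section $X$ is a one-dimensional compactum with a model $p\colon X\to R$, and $h$ is an expansive homeomorphism of $X$. We do not assume that $X$ is connected, as the more general case is needed in Section 5. By Lemma \ref{cont}(1), after replacing $h$ by $h^{-1}$ if necessary, $X$ contains a non-degenerate $u$-continuum.

We form $\tX$, $\thh$ and $\varphi$ as in Section 2, using the metric of Theorem \ref{fathi}. Decrease $c$ so that $2c\leqslant\kappa$ and $\thh^{\pm1}$ take sets of diameter at most $c$ to sets of diameter at most $\kappa$.

\subsection{Unstable continua in the cover.}
For $x,y\in\tX$ write $x\sim y$ if $\td(\thh^{-n}x,\thh^{-n}y)\leqslant c$ for all $n\geqslant0$. Distances of this size agree with the corresponding distances in $X$, so parts (1) and (2) of Lemma \ref{hyp} hold for $\sim$.

Let $\UU$ be the set of continua $M\subset\tX$ with $\diam\thh^{-n}M\to0$ as $n\to\infty$. It is invariant under $F$ and under $\thh^{\pm1}$. A $u$-continuum $C\subset X$ lifts isometrically to a continuum $M\subset\tX$. By our choice of $c$, induction on $n$ gives $\diam\thh^{-n}M=\diam h^{-n}C$. So $\UU$ has non-degenerate members.

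\begin{lemma}\label{disjoint}
If $M\in\UU$ and $1\neq g\in F$, then $M\cap gM=\emptyset$.
\end{lemma}

\begin{proof}
If $x$ and $gx$ both lie in $M$, then the distance from $\thh^{-n}x$ to $\varphi^{-n}(g)\thh^{-n}x$ tends to zero. Since $\varphi^{-n}(g)\neq1$, this contradicts (\ref{systole}).
\end{proof}

A \emph{chain} of length $l$ is a sequence $z_0\sim z_1\sim\cdots\sim z_l$. The next proposition is where dimension one is used. The idea that an unstable continuum cannot fold in a tree goes back to Mouron \cite{M1}; we apply it in the universal cover of a graph.

\begin{prop}\label{chains}
There is a constant $A$ such that any two points $x,y$ of any $M\in\UU$ are joined by a chain in $M$ of length at most $A(\td(x,y)+1)$. Consequently
\begin{equation}\label{contract}
\td(\thh^{-n}x,\thh^{-n}y)\leqslant Ac\,\lambda^{-n}\big(\td(x,y)+1\big)\qquad\text{for all }n\geqslant0.
\end{equation}
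\end{prop}

\begin{proof}
As $\dim X=1$, there is a map $q\colon X\to G$ to a finite connected simplicial graph whose fibres have diameter less than $c/2$. Subdivide $G$ and give each new edge length $1$. If the subdivision is fine enough, any two points whose images are at most $2$ apart are at most $c/2$ apart. Let $\tq\colon\tX\to T$ be the lift from Proposition \ref{lift}, and for $z\in\tX$ choose a vertex $\tau(z)$ of the tree $T$ nearest to $\tq(z)$.

Call two vertices \emph{neighbours} if they are equal or adjacent. If $\tau(z)$ and $\tau(z')$ are neighbours, then the images of $z$ and $z'$ in $X$ are at most $c/2$ apart. If also $z\sim z'$, it follows that $\td(z,z')\leqslant c/2$.

Let $x,y\in M\in\UU$. Since $\diam\thh^{-n}M\leqslant c$ for all but finitely many $n\geqslant 0$, any two sufficiently close points of $M$ are related by $\sim$. As $M$ is connected, there is a chain $x=z_0,\dots,z_l=y$ in $M$ with $d_T(\tq z_i,\tq z_{i+1})<1$ for all $i$. Put $\tau_i=\tau(z_i)$, so that $\tau_i$ and $\tau_{i+1}$ are neighbours.

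We claim that $z_i\sim z_j$ whenever $\tau_i$ and $\tau_j$ are neighbours. We use induction on $j-i$, the case $j-i\leqslant1$ being clear. Let $j-i\geqslant2$. There is an index $m$ with $i<m<j$ such that $\tau_m$ is a neighbour of both $\tau_i$ and $\tau_j$. Indeed, if $\tau_i=\tau_j$ we take $m=i+1$. Otherwise, $T$ being a tree, the walk $\tau_i,\dots,\tau_j$ crosses the edge joining $\tau_i$ to $\tau_j$, and one of the two indices at that step lies strictly between $i$ and $j$. By induction $z_i\sim z_m\sim z_j$, and both distances are at most $c/2$. Lemma \ref{hyp}(2) gives $z_i\sim z_j$, proving the claim.

The walk $\tau_0,\dots,\tau_l$ visits every vertex of the geodesic from $\tau(x)$ to $\tau(y)$. Choose one $z_i$ over each of these vertices, beginning with $x$ and ending with $y$. By the claim this gives a chain of length at most $d_T(\tau(x),\tau(y))+1$. Proposition \ref{lift}(1) now yields $A$. Applying Lemma \ref{hyp}(1) to each step of the chain gives (\ref{contract}).
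\end{proof}

Fix a basis of $F$, and let $|\varphi^n|$ be the greatest word length of the image of a basis element under $\varphi^n$. We say that $\varphi$ \emph{grows exponentially} if $\limsup|\varphi^n|^{1/n}>1$.

\begin{prop}\label{growth}
The members of $\UU$ have unbounded diameters, and $\varphi$ grows exponentially. In particular $F$ has rank at least two.
\end{prop}

\begin{proof}
Take distinct points $x,y$ in some $M\in\UU$. Applying (\ref{contract}) to $\thh^nM$ gives
\begin{equation}\label{expand}
\td(\thh^nx,\thh^ny)+1\geqslant\lambda^n\,\td(x,y)/Ac ,
\end{equation}
which proves the first assertion. Choose a compact set $K\supset M$ with $FK=\tX$, and a finite set $P\subset F$ with $\thh(K)\subset PK$. Then
$$\thh^n(K)\subset\varphi^{n-1}(P)\cdots\varphi(P)\,P\,K .$$
So $\diam\thh^nK$ is at most a constant multiple of $1+\sum_{j<n}|\varphi^j|$. Comparison with (\ref{expand}) gives $\limsup|\varphi^n|^{1/n}\geqslant\lambda$.
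\end{proof}

This proves Theorem \ref{thm2}(1).

\begin{example}
The attractor of a derived from Anosov diffeomorphism of the torus with one source is expansive, and has the shape of a wedge of two circles \cite{CH}. So rank two does occur. A plane curve with three complementary domains has the same shape, and to exclude it we must use the embedding.
\end{example}

\subsection{Lines carried by unstable continua.}
A member of $\UU$ may make long excursions away from the geodesic between two of its points. We show next that these can be avoided. We use the stability of quasi-geodesics in hyperbolic spaces \cite[III.H.1.7]{BH}, which applies to $\tX$ because it is quasi-isometric to a tree.

\begin{prop}\label{straight}
There is a constant $K_0$ such that any two points $x,y$ of any $M\in\UU$ lie in a subcontinuum $I\subset M$ with $\tp(I)$ contained in the $K_0$-neighbourhood of the geodesic $[\tp x,\tp y]$.
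\end{prop}

\begin{proof}
For $n\geqslant0$ let $\gamma_n$ be a shortest chain in $\thh^nM$ from $\thh^nx$ to $\thh^ny$. Each subchain is again shortest, so by Proposition \ref{chains} the points $z_i$ of $\gamma_n$ satisfy
$$A^{-1}|i-j|-1\leqslant\td(z_i,z_j)\leqslant c\,|i-j| .$$
Thus $\gamma_n$ and $\thh^{-1}\gamma_{n+1}$ are quasi-geodesics with the same endpoints, and with constants independent of $M,x,y,n$. Hence there is a uniform constant $K_1$ such that each $z\in\thh^{-1}\gamma_{n+1}$ lies within $K_1$ of some $z'\in\gamma_n$. Both $z$ and $z'$ lie in $\thh^nM\in\UU$, so (\ref{contract}) gives
$$\td(\thh^{-n}z,\thh^{-n}z')\leqslant Ac(K_1+1)\lambda^{-n}.$$

Put $\Gamma_n=\thh^{-n}\gamma_n\subset M$. Summing these estimates, every $\Gamma_n$ lies within $Ac(K_1+1)/(1-\lambda^{-1})$ of $\gamma_0$. In turn, $\tp(\gamma_0)$ lies within a uniform distance of $[\tp x,\tp y]$. The sequence $\Gamma_n$ runs from $x$ to $y$ in steps of size at most $c\lambda^{-n}$. So the Hausdorff limit of a subsequence of the $\Gamma_n$ is a continuum $I$ as required.
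\end{proof}

The following definition is modelled on the attracting laminations of Bestvina, Feighn and Handel \cite{BFH}.

\begin{definition}
Let $\LL$ be the set of bi-infinite geodesics in $\tR$, each finite segment of which is contained in $[\tp x,\tp y]$ for some points $x,y$ of some $M\in\UU$.
\end{definition}

\begin{prop}\label{lines}
The set $\LL$ is non-empty, $F$-invariant and closed. It does not contain the axis of any $g\neq1$.
\end{prop}

\begin{proof}
Invariance and closedness are immediate from the definition. By Proposition \ref{growth} the segments $[\tp x,\tp y]$ can be arbitrarily long. Translate their midpoints into a compact set and pass to a limit to obtain a member of $\LL$.

Suppose that the axis of $g\neq1$ is in $\LL$, and fix $x_0\in\tX$. For $M\in\UU$ the set $\tp(M)$ is connected, so it contains the geodesic between any two of its points. Hence there is a constant $C$ such that, for each $m\geqslant1$, some member of $\UU$ contains points $y_m$ and $z_m$ within $C$ of $x_0$ and $g^mx_0$ respectively.

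Fix $n$, and put $x_1=\thh^{-n}x_0$. As $\thh^{-n}$ is a quasi-isometry, $\thh^{-n}y_m$ and $\thh^{-n}z_m$ lie within a distance independent of $m$ from $x_1$ and $\varphi^{-n}(g)^mx_1$. Apply (\ref{contract}) to $y_m,z_m$, divide by $m$ and let $m\to\infty$. Writing $\|\cdot\|$ for translation length in $\tR$, we obtain
$$\|\varphi^{-n}(g)\|\leqslant Ac\,\lambda^{-n}\|g\| .$$
For large $n$ this contradicts (\ref{systole}).
\end{proof}

\begin{remark}
Lemma \ref{disjoint} and Proposition \ref{lines} use the inverse of $\varphi$. For the dyadic solenoid the corresponding endomorphism is doubling on $\Z$, which is not onto, and the $\lim^1$ invariant of \cite{CH} is non-trivial. The solenoid is expansive although it is an inverse limit of circles, and its leaves do follow an axis.
\end{remark}

\subsection{Curves in the sphere.}
Suppose now that $X\subset S^2$ is a curve with $k<\infty$ complementary domains. Take $N$ and the model from Lemma \ref{plane}(1). Proposition \ref{growth} shows that $k\geqslant3$, so we may give $N$ a hyperbolic metric with geodesic boundary. Its universal cover $\tN$ is a convex subset of the hyperbolic plane.

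Homotopic maps induce isomorphic covers, so $\tX$ is equivariantly homeomorphic to the preimage of $X$ in $\tN$. This identification is a quasi-isometry. Each line $L$ in $\tR$ determines a complete geodesic $L^*$ in $\tN$ with the same endpoints at infinity, and $L\mapsto L^*$ is an equivariant homeomorphism between the two spaces of lines.

\begin{prop}\label{lamination}
The surface $N$ contains a non-empty geodesic lamination with no closed leaf.
\end{prop}

\begin{proof}
Let $L\in\LL$, with endpoints $\xi,\eta$. We first show that $L^*$ does not cross any translate $gL^*$. Suppose that it does; then $g\neq1$.

Choose $M_i\in\UU$ and $x_i,y_i\in M_i$ with $x_i\to\xi$ and $y_i\to\eta$. By Proposition \ref{straight} and the stability of quasi-geodesics, there are continua $I_i\subset M_i$ which contain $x_i,y_i$ and lie within a uniform distance $K_2$ of the hyperbolic segment $[x_i,y_i]$. Let $L_i$ be the complete geodesic of the hyperbolic plane through $x_i$ and $y_i$, so that $L_i\to L^*$. Let $J_i$ be the union of $I_i$, the two rays of $L_i-[x_i,y_i]$, and their endpoints at infinity. This is a continuum in the closed disc.

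For large $i$ the endpoints of $L_i$ and $gL_i$ are distinct and interlace on the circle at infinity. So $J_i$ and $gJ_i$ meet at a point of the hyperbolic plane. That point is within $K_2$ of both $L_i$ and $gL_i$. These geodesics converge to a crossing pair, so the point stays in a fixed compact set. The added rays and their $g$-translates leave every compact set as $i\to\infty$. Hence $I_i$ meets $gI_i$ for large $i$, contrary to Lemma \ref{disjoint}.

Thus $L^*$ projects to a simple geodesic in $N$, whose closure is a geodesic lamination. Since $\LL$ is closed and invariant, every leaf comes from a line of $\LL$. By Proposition \ref{lines}, no leaf is closed.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}(2).}
It remains to exclude $k=3$. In that case $N$ is a pair of pants, and every non-empty geodesic lamination in a pair of pants has a closed leaf. This is standard: a lamination contains a minimal one, a minimal lamination is a Hausdorff limit of simple closed geodesics \cite[\S I.4.2]{CEG}, and the only simple closed geodesics in $N$ are its three boundary circles. This contradicts Proposition \ref{lamination}.\qed

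\section{Continua of dimension two}

In this section $X$, $k$ and $h$ are as in Theorem \ref{thm3}. We write $\dist$ for spherical distance, and keep $d$ and $\diam$ for the metric of Theorem \ref{fathi}. By invariance of domain, $h^{\pm1}$ take subsets of $X$ that are open in $S^2$ to sets open in $S^2$.

\subsection{Minimal full sets.}
We first rule out two-dimensional unstable sets. The lemma plays the part that the absence of Lyapunov stable points plays in \cite{L,H}.

\begin{lemma}\label{nodisc}
No closed round disc in $X$ is a $u$-continuum.
\end{lemma}

\begin{proof}
Suppose that $\Delta$ is such a disc. Choose $\epsilon_0>0$ so that $d(x,y)\geqslant c$ implies $\dist(x,y)>\epsilon_0$. For $x$ in the interior of $\Delta$ put
$$V_n(x)=\{y\in\Delta\mid d(h^jx,h^jy)<c\text{ for }0\leqslant j\leqslant n\}.$$
If $y$ is in the closure of $V_n(x)$, then $h^nx\sim_u h^ny$, so $d(h^jx,h^jy)\leqslant\lambda^{j-n}c$ for $j\leqslant n$. Hence these closures shrink to $x$ as $n\to\infty$. For large $n$, therefore, $V_n(x)$ is open in $S^2$, and its frontier points satisfy $d(h^nx,h^ny)=c$.

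It follows that $h^nV_n(x)$ is an open set containing $h^nx$, whose frontier is at spherical distance greater than $\epsilon_0$ from $h^nx$. So it contains a round disc of radius $\epsilon_0$. For any finite number of distinct points $x$, the sets $V_n(x)$ are disjoint when $n$ is large. Thus $S^2$ contains arbitrarily many disjoint discs of radius $\epsilon_0$, which is absurd.
\end{proof}

\begin{definition}
A closed set $Z\subset X$ is \emph{full} if none of its complementary domains is contained in $X$. The \emph{hull} $\widehat B$ of a closed set $B\subset X$ is the union of $B$ with those of its complementary domains that are contained in $X$.
\end{definition}

Each complementary domain of a full set contains a complementary domain of $X$. So a full set has at most $k$ complementary domains. The hull of $B$ is closed and full, and lies in every full set containing $B$.

If $B$ is invariant, so is $\widehat B$. Indeed, let $V\subset X$ be a complementary domain of $B$. Then $h^{\pm1}(V)$ is open, connected and disjoint from $B$, and has frontier in $B$. So it is again a complementary domain of $B$ contained in $X$.

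Minimal invariant sets of positive dimension were used by Kato in his work on continuum-wise expansive homeomorphisms. We need a version for full sets.

\begin{lemma}\label{minimal}
Among the closed, invariant, full subsets of $X$ which are not totally disconnected, there is a minimal one, $Z$. Every closed invariant subset of $Z$ which is not totally disconnected contains the frontier of $Z$.
\end{lemma}

\begin{proof}
The set $X$ itself belongs to this family. By Lemma \ref{hyp}(3), every member contains a continuum of diameter at least $c$. By compactness of the space of continua, so does the intersection of any nested collection of members. This intersection is closed and invariant. It is full, since each of its complementary domains contains a complementary domain of one of the members. Zorn's lemma gives $Z$.

If $B\subset Z$ is closed, invariant and not totally disconnected, then $\widehat B=Z$ by minimality. Every point of $\widehat B-B$ is interior to $\widehat B$, so $B$ contains the frontier of $Z$.
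\end{proof}

\subsection{The interior of a minimal full set.}
We now show that $Z$ is one-dimensional. If it were not, $s$-continua and $u$-continua would cross at its frontier, and would enclose a frontier point.

\begin{prop}\label{nowheredense}
The set $Z$ of Lemma \ref{minimal} has empty interior.
\end{prop}

\begin{proof}
Suppose not, and let $Y$ be the frontier of $Z$. It is closed and invariant. It separates $S^2$, so it is not totally disconnected. By Lemma \ref{cont}(1), after replacing $h$ by $h^{-1}$ if necessary, $Y$ contains a non-degenerate $u$-continuum.

By Lemmas \ref{cont}(1) and \ref{nodisc}, $Z$ contains a non-degenerate $s$-continuum. Apply Lemma \ref{cont}(3) to $h^{-1}$, and then Lemma \ref{minimal}. We find that
\begin{equation}\label{everypoint}
\text{every point of $Y$ lies on an $s$-continuum of diameter $c$ in $Z$.}
\end{equation}

\smallskip
\noindent\emph{Step 1: many parallel $u$-continua.}
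Let $\mathcal C$ be the compact space of $u$-continua of diameter $c$ in $Y$. A non-degenerate continuum contains arbitrarily large finite families of disjoint non-degenerate subcontinua. So by Lemma \ref{cont}(2), $\mathcal C$ contains arbitrarily large finite families of pairwise disjoint members. By compactness there is a $U_\infty\in\mathcal C$ every neighbourhood of which contains arbitrarily large such families.

Fix $o\in U_\infty$, and choose $r>0$ so small that
\begin{itemize}
\item $U_\infty$ has a point at spherical distance greater than $5r$ from $o$;
\item the open disc $D$ of radius $6r$ about $o$ contains none of the finitely many complementary domains of $Z$;
\item $\diam(Z\cap D)\leqslant c/2$.
\end{itemize}
Write $\mathbb A[a,b]$ for the annulus $\{z\mid ar\leqslant\dist(z,o)\leqslant br\}$.

Choose $0<\sigma\leqslant r/2$ so that every subset of $X$ of $d$-diameter $c$ has spherical diameter at least $\sigma$. By (\ref{everypoint}), each $y\in Y\cap\mathbb A[2,4]$ lies on an $s$-continuum $S_y\subset Z$ of spherical diameter exactly $\sigma$. Note that $S_y\subset\mathbb A[\frac32,\frac92]$.

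The $s$-continua of spherical diameter $\sigma$ form a compact family. None is contained in $U_\infty$, by Lemma \ref{hyp}(3). Hence there is an $\eta$ with $0<\eta<r/2$ such that each of them has a point at spherical distance at least $3\eta$ from $U_\infty$. Cover the compact set
$$\{z\in\mathbb A[\tfrac32,\tfrac92]\mid\dist(z,U_\infty)\geqslant3\eta\}$$
by closed discs $\Delta_1,\dots,\Delta_m$ of radius $\eta$ with centres in that set. These discs lie in the interior of $\mathbb A[1,5]$, and every $S_y$ meets one of them.

Now take $7m+1$ disjoint members of $\mathcal C$ very close to $U_\infty$. They lie within $\eta$ of $U_\infty$ and meet both sides of $\mathbb A[1,5]$. Passing to subcontinua, we obtain disjoint $u$-continua
$$U_1,\dots,U_{7m+1}\subset Y\cap\mathbb A[1,5],$$
each of which meets both boundary circles of $\mathbb A[1,5]$ and misses all the discs $\Delta_i$.

\smallskip
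\noindent\emph{Step 2: the $s$-continua cross them.}
We claim that there is an index $j$ such that, for every $y\in U_j\cap\mathbb A[2,4]$, the continuum $S_y$ meets at least two of the $U_l$ with $l\neq j$.

If not, choose for each $j$ a point $b_j\in U_j\cap\mathbb A[2,4]$ such that $S_{b_j}$ meets at most one other $U_l$. Some disc $\Delta_i$ meets $S_{b_j}$ for eight different values of $j$. Call a pair $\{j,l\}$ of these eight indices \emph{bad} if $S_{b_j}$ meets $U_l$ or $S_{b_l}$ meets $U_j$. There are at most eight bad pairs, and each lies in six of the $56$ triples. So some triple contains no bad pair; we renumber it as $\{1,2,3\}$.

Let $a_1=o$, let $a_2$ be the antipode of $o$, and let $a_3$ be the centre of $\Delta_i$. For $j=1,2,3$ define continua as follows.
\begin{itemize}
\item $E_{1j}$ is the union of $U_j$ and a radial arc to $a_1$ from a point of $U_j$ on the inner circle of $\mathbb A[1,5]$.
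\item $E_{2j}$ is the union of $U_j$ and a radial arc to $a_2$ from a point of $U_j$ on the outer circle.
\item $E_{3j}=S_{b_j}\cup\Delta_i$.
\end{itemize}
For $j\neq l$, the sets $E_{1j}$ and $E_{2l}$ are disjoint. Also $E_{3j}$ lies in the interior of $\mathbb A[1,5]$ and misses $U_l$, so it misses both $E_{1l}$ and $E_{2l}$. This contradicts Lemma \ref{K33}, and proves the claim.

\smallskip
\noindent\emph{Step 3: an enclosed frontier point.}
Fix $j$ as in the claim. The set $U_j\cap\mathbb A[2,4]$ is infinite. So it contains distinct points $y,y'$ such that $S_y$ and $S_{y'}$ meet the same two continua $U_l$ and $U_{l'}$, where $j,l,l'$ are distinct.

The continua $S_y$ and $S_{y'}$ are disjoint. For both lie in $Z\cap D$, which has diameter at most $c/2$, so a common point would give $y\sim_s y'$ by Lemma \ref{hyp}(2). As $y\sim_u y'$, this would force $y=y'$.

Lemma \ref{theta} now shows that one of $U_j,U_l,U_{l'}$ meets the interior of $Z$. But all three lie in the frontier $Y$. This contradiction completes the proof.
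\end{proof}

\noindent{\bf Proof of Theorem \ref{thm3}.}
Let $Z$ be as in Lemma \ref{minimal}. It has at most $k$ complementary domains, and by Proposition \ref{nowheredense} it is one-dimensional. If $Z$ did not separate $S^2$, then by Lemma \ref{plane}(2) it would have a model with trivial fundamental group, contrary to Proposition \ref{growth}. So $Z$ separates $S^2$, and therefore some component $C$ of $Z$ does.

Since $Z$ is nowhere dense, each complementary domain of a closed subset of $Z$ contains a complementary domain of $Z$. Hence every closed subset of $Z$, and in particular the curve $C$, has at most $k$ complementary domains.

By Alexander duality, the number of complementary domains of a proper compact subset of $S^2$ exceeds the rank of its first \v{C}ech cohomology group by one. Applying this to finite unions of components, we see that at most $k-1$ components of $Z$ separate $S^2$. It also shows that $h$ permutes these components. Thus a positive power of $h$ preserves $C$.\qed

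\medskip
Together with Theorem \ref{thm2}, this proves Theorem \ref{thm1}.

\end{document}
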